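\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[a4paper,textwidth=170mm,textheight=235mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calF}{\mathcal F}
\newcommand{\calW}{\mathcal W}
\newcommand{\calG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \textsl{#2}\par\smallskip}
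\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Secular drift on the compact attractor\\ for NLS equations with flat mass curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider radial solutions of $iu_t+\Delta u+g(u)=0$ in $\R^N$. For $N\ge5$, Tao proved that a bounded radial solution is asymptotically the sum of a free wave and a part that moves in a compact set. He left open whether the radiation can make this part drift forever, and expected that dispersion prevents it. We show that drift does occur. For every $N\geq2$ we construct a smooth nonlinearity, satisfying Tao's hypotheses when $N\ge5$, whose normalized ground states at one mass form an arc of solitons not related by any symmetry. Every radial $H^1$ function is the radiation of a solution attracted by this arc. For Baire generic radiation, every such solution travels between the two ends of the arc infinitely many times.
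\end{abstract}

\noindent\textbf{MSC2020:} 35Q55, 35B40, 35B41, 35C08, 35J20, 58C15.

\noindent\textbf{Key words:} nonlinear Schr\"odinger equations, compact attractor, secular drift, normalized ground states, $L^2$-critical exponent, Lagrangian functional, Nash--Moser theorem.

\tableofcontents

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of radially symmetric solutions to
\begin{equation}\label{nls}
 i\partial_tu+\Delta u+g(u)=0\quad\text{in }\R\times\R^N,\qquad N\ge2,
\end{equation}
where $g(z)=G'(|z|)z/|z|$. According to the soliton resolution conjecture, a typical bounded solution should split into solitons and a free wave. For general nonlinearities and large data, weaker decompositions are available; see \cite{Tao04,Tao07,LiSo}. We first fix some notation and recall the result from which our question arises.

Let $E\coloneqq H^1_r(\R^N,\C)$ be the space of radial $H^1$ functions. Writing $G(u)$ for $G(|u|)$, the mass and the energy are
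\[
 M(u)\coloneqq\frac12\|u\|_2^2,\qquad \calI(u)\coloneqq\int_{\R^N}\frac12|\nabla u|^2-G(u)\,dx .
\]
We shall work with nonlinearities satisfying
\begin{itemize}
\item[(g0)] $G$ is real valued and belongs to $C_c^\infty((0,\infty))$.
\end{itemize}

\begin{Theorem}[{\cite[Theorem 1.12]{Tao07}}]\label{thm:tao}
Let $N\ge5$, $1+\frac4N<\bar p<1+\frac4{N-2}$ and $0<\gamma\le\min\{\bar p-1,1\}$. Assume
\[
 |g(z)|\le C|z|^{\bar p},\quad |g'(z)|\le C|z|^{\bar p-1},\quad
 |g'(z)-g'(w)|\le C|z-w|^\gamma(|z|+|w|)^{\bar p-1-\gamma}.
\]
For each $\Lambda>0$ there is a compact, flow invariant set $\mathcal K_\Lambda\subset E$ with the following property. Every solution with $\sup_{t\ge0}\|u(t)\|_E\le\Lambda$ has a unique $u_+\in E$ such that
\[
 u(t)=e^{it\Delta}u_++w(t)+o_E(1)\quad\text{as }t\to+\infty,\qquad w(t)\in\mathcal K_\Lambda .
\]
\end{Theorem}

Condition (g0) implies these bounds for all such $\bar p$ and $\gamma$. Right after the theorem, Tao points out that $w$ is not claimed to solve \eqref{nls}, because the radiation might cause a long-term drift in the secular modes of $\mathcal K_\Lambda$. He writes: ``In high dimension one expects that the strong dispersive properties of the equation will in fact rule out this scenario, but we were unable to do so here''. Our goal is to show that the scenario occurs in every dimension, and that it occurs on a set of ground states.

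Set $p\coloneqq1+\frac4N$, let $\omega$ be the positive radial $H^1$ solution of $-\Delta\omega+\omega=\omega^p$, and put $m_1\coloneqq M(\omega)$. We define
\[
 d\coloneqq\inf\{\calI(u)\mid u\in E,\ M(u)=m_1\},\qquad
 \calM_d\coloneqq\{u\in E\mid M(u)=m_1,\ \calI(u)=d\}.
\]
By symmetrization, $d$ does not change if $E$ is replaced by $H^1(\R^N,\C)$.

\begin{Theorem}\label{thm:main}
Let $N\ge2$. There exist $G$ satisfying {\rm(g0)}, an interval $K=[\mu_-,\mu_+]$ with $0<\mu_-<\mu_+$, and a smooth curve $K\ni\mu\mapsto\phi_\mu\in E$ of positive solutions to $-\Delta\phi+\mu\phi=g(\phi)$, for which the following hold.
\begin{enumerate}
\item $d<0$ and $\calM_d=\{e^{i\theta}\phi_\mu\mid\theta\in\R,\ \mu\in K\}$.
\item For every $u_+\in E$ there are a bounded solution $u\in C(\R,E)$ of \eqref{nls} and continuous functions $\theta(t)\in\R$, $\mu(t)\in K$ such that
\begin{equation}\label{decomp}
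 \big\|u(t)-e^{it\Delta}u_+-e^{i\theta(t)}\phi_{\mu(t)}\big\|_E\to0\quad\text{as }t\to+\infty .
\end{equation}
\item There is a dense $G_\delta$ set $\calG\subset E$ such that, if $u_+\in\calG$, every solution satisfying \eqref{decomp} has
\[
 \liminf_{t\to+\infty}\mu(t)=\mu_-,\qquad \limsup_{t\to+\infty}\mu(t)=\mu_+ .
\]
The set $\calG$ contains arbitrarily small functions $u_+$ such that $\hat u_+$ has compact support and $|x|^su_+\in L^2$ for all $s\in[0,\frac12)$.
\end{enumerate}
\end{Theorem}

As a consequence, the bound part $w$ cannot be chosen to solve the equation, even modulo symmetries.

\begin{Corollary}\label{cor:main}
Let $u_+\in\calG$ and let $u$ satisfy \eqref{decomp}. Then $\int G(u(t))\,dx$ has no limit as $t\to+\infty$. Moreover:
\begin{enumerate}
\item there are no $H^1$ solution $w$ of \eqref{nls} and functions $\vartheta(t)$, $y(t)$ such that
\[
u(t)=e^{it\Delta}u_++e^{i\vartheta(t)}w(t,\cdot-y(t))+o_{H^1}(1);
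\]
\item there are no $v_+,Q_1,\dots,Q_n\in H^1$ and functions $\vartheta_j(t)$, $y_j(t)$, with $|y_j-y_l|\to\infty$ for $j\ne l$, such that $u(t)=e^{it\Delta}v_++\sum_je^{i\vartheta_j(t)}Q_j(\cdot-y_j(t))+o_{H^1}(1)$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Some comments on the scope of these results are in order.
\begin{enumerate}
\item The nonlinearity is specially constructed. We make no claim about pure powers or generic $g$. Genericity in Theorem \ref{thm:main} refers to the radiation, not to the initial datum.
\item The drift is not a feature of large solutions. If $u_+$ is small, the conservation laws keep $u(t)$ close to $\calM_d$ for all times, as in Cazenave and Lions \cite{CaLi}.
\item Some restriction on $u_+$ is needed in {\rm(iii)}. If $\hat u_+\in C_c^\infty(\R^N\setminus\{0\})$, then $\mu(t)$ converges; see Remark \ref{rem:conv}.
\end{enumerate}
\end{Remark}

The construction of $G$ rests on an idea of Cingolani, Gallo, Ikoma and Tanaka \cite{CGIT24,CGIT25}. They consider the Lagrangian functional of Hirata and Tanaka \cite{HiTa},
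\[
 I(\mu,u)\coloneqq\calI(u)+\mu\big(M(u)-m_1\big),
\]
and its ground state level $b(\mu)$ at frequency $\mu$. This level vanishes identically for the critical power $s^p$, and it satisfies $d=\inf_\mu b(\mu)$; see \cite[Remark 1.11]{CGIT25} and also \cite{DST,JeLu}. In \cite[Subsection 3.2]{CGIT25}, the power is modified on chosen ranges of amplitudes in order to choose the sign of $b$ at given frequencies. We use the same mechanism to prescribe $b$ exactly on an interval. This leads to an Abel equation with loss of derivatives, which we solve by the Nash--Moser theorem. (For $N=1$ the mass curve is given by an exact Abel transform, as noticed by Kaplan \cite{Kap}.) We choose for $b$ a well with a flat bottom.

The same function $b$ is the potential in a Newton equation for the frequency of a slowly moving soliton. Equations of this type were studied near solitons of minimal mass in \cite{CoPe,MRS,CuMa}. In our well, a wave packet of amplitude $\eps$ gives the frequency a velocity of order $\eps^2$, so the soliton crosses the well in a time of order $\eps^{-2}$.

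\begin{Remark}
The closest earlier results are those of Chen, Holmer and Shen \cite{CHS5,CHS3} on the energy critical wave equation in dimensions five and three. The scheme of moving a soliton by the quadratic impulses of widely spaced, high frequency packets is theirs. Their soliton is nonradial and sign-changing, and it moves inside one orbit of the conformal group. In \cite{CHSc} they show that an arc of conformally inequivalent stationary states would also produce drift, and they conjecture that no such arc exists for that equation. Drift along the scaling orbit was known in other critical problems; see for instance \cite{GNT}.

Here the solution is radial, the solitons are energy minimizers, no symmetry generates the arc, and the conclusion holds for generic radiation. The proof of the drift also differs. It uses conservation laws in place of dispersive estimates around the moving soliton, which is why it works in all dimensions.
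\end{Remark}

Section \ref{sec:pre} collects known facts. In Section \ref{sec:G} we construct $G$ and prove Theorem \ref{thm:main} (i). Section \ref{sec:slow} describes the motion near $\calM_d$, and Section \ref{sec:kick} the effect of one wave packet. The proofs are completed in Section \ref{sec:end}.

\section{Preliminaries}\label{sec:pre}

We write $\ip uv\coloneqq\operatorname{Re}\int u\bar v\,dx$ and $\jp t\coloneqq(1+t^2)^{1/2}$. Derivatives of $g$ are real derivatives on $\C=\R^2$. The symbols $O(\jp t^{-\infty})$ and $O(\eps^\infty)$ denote decay faster than every power.

\medskip\noindent\textbf{I. Exact and approximate solutions.}

Assume (g0). Then \eqref{nls} is globally well posed in $L^2$ and in $E$, and $M$ and $\calI$ are conserved \cite{Caz}. Since $|G(s)|\le Cs^2$, these two quantities control the norm of $E$. By the radial lemma \cite{Str}, for every $\Lambda$ there is $R_\Lambda$ such that
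\begin{equation}\label{loc}
 \|v\|_E\le\Lambda\quad\Longrightarrow\quad G(v),\ g(v),\ g'(v),\ g''(v)\ \text{vanish outside the ball }B_{R_\Lambda}.
\end{equation}
In particular, $v\mapsto\int G(v)\,dx$ and $v\mapsto g(v)\in L^2$ send weakly convergent sequences of $E$ to convergent ones.

An \emph{approximate solution} is a function $v\in C_tE\cap C^1_tH^{-1}$ whose error $e[v]\coloneqq iv_t+\Delta v+g(v)$ belongs to $C_tE$. Differentiating $\|e^{-it\Delta}v\|_2^2$, $\|\nabla e^{-it\Delta}v\|_2^2$ and $\int G(v)\,dx$, we get
\begin{equation}\label{cons}
 \Big|\frac d{dt}M(v)\Big|+\Big|\frac d{dt}\calI(v)\Big|\le C_\Lambda\|e[v]\|_E\qquad\text{if }\|v\|_E\le\Lambda .
\end{equation}
Let $\calW\coloneqq\{h\in E\mid\hat h\in C_c^\infty(\R^N\setminus\{0\})\}$, which is dense in $E$. If $h\in\calW$ and $\|v\|_E+\|h\|_E\le\Lambda$, then \eqref{loc} and the chain rule give
\begin{equation}\label{subtract}
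 \big\|e[v-e^{it\Delta}h]-e[v]\big\|_E=\big\|g(v-e^{it\Delta}h)-g(v)\big\|_E\le C_\Lambda\|e^{it\Delta}h\|_{C^1(B_{R_\Lambda})}.
\end{equation}
By non-stationary phase, the right-hand side is $O(\jp t^{-\infty})$. So is $\ip{e^{it\Delta}h}\varphi$ for each Schwartz function $\varphi$.

\medskip\noindent\textbf{II. The critical power.}

Put $\omega_\mu\coloneqq\mu^{N/4}\omega(\sqrt\mu\,\cdot)$ and $G_0(s)\coloneqq s^{p+1}/(p+1)$, and let $\calI_0$ be the corresponding energy. We use the following facts from \cite{BeLi,Kwo,We83,We85}.
\begin{itemize}
\item[(a)] $\omega'(r)<0$ for $r>0$, $\omega''(0)<0$, and $\omega'(r)/\omega(r)\to-1$ as $r\to\infty$.
\item[(b)] If $u\in E\setminus\{0\}$ and $M(u)\le m_1$, then $\calI_0(u)\ge0$, with equality exactly when $u=e^{i\theta}\omega_\mu$ for some $\theta$ and $\mu$.
\item[(c)] $L_0\coloneqq-\Delta+1-p\omega^{p-1}$ is invertible on radial $L^2$ functions and non-negative on $\{\omega\}^\perp$.
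\end{itemize}

\medskip\noindent\textbf{III. Tame maps.}

We follow the terminology of Hamilton \cite{Ham}. A continuous map $\mathcal P$ between graded Fr\'echet spaces is \emph{tame} if locally $\|\mathcal P(A)\|_j\le C_j(1+\|A\|_{j+j_0})$ for all large $j$, with $j_0$ fixed. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Products, compositions, differentiation, integration and inversion of diffeomorphisms are smooth tame for the $C^j$ norms \cite[II.2]{Ham}. We need two more results.
\begin{itemize}
\item If a smooth tame family of linear maps has a tame family of inverses, then the family of inverses is smooth tame \cite[Theorem II.3.1.1]{Ham}.
\item Let $\mathcal P$ be a smooth tame map between tame spaces with $\mathcal P(0)=0$, and suppose that $D\mathcal P$ has a smooth tame family of right inverses near $0$. Then $\mathcal P$ has a smooth right inverse near $0$ which sends $0$ to $0$ \cite[Theorem III.1.1.3]{Ham}.
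\end{itemize}
The spaces that we use are $X\coloneqq C_b^\infty(\R)$, the space $C_0^\infty[a,b]$ of smooth functions which are flat at both ends, and
\[
 \calF\coloneqq\{\beta\in C^\infty[1,6]\mid\beta^{(j)}(1)=0\text{ for all }j\geq0\}.
\]
The first is tame by the Littlewood--Paley decomposition, and the second by \cite[II.1.3]{Ham}. The third is a tame direct summand of $C_0^\infty[1,6]\times C^\infty[1,6]$, by a partition of unity.

\medskip\noindent\textbf{IV. The free resolvent.}

For fixed $R$, the operator $\mathbf 1_{B_R}(-\Delta-z-i0)^{-1}\mathbf 1_{B_R}$ on $L^2(B_R)$ is a smooth function of $z\in\R\setminus\{0\}$. This operator and its $z$-derivative have norm at most $C_R|z|^{-1/2}$ for $|z|\ge1$; see \cite{Agm,Vai}.

\section{An arc of ground states: proof of Theorem \ref{thm:main} (i)}\label{sec:G}

Set $q\coloneqq1+\frac2N$ and $J\coloneqq[\frac12,9]$. For $A\in X$ we consider
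\[
 g_A(s)\coloneqq s^p+A(\log s)s^q,\qquad G_A(s)\coloneqq\int_0^sg_A,
\]
and we denote by $I_A$ the associated Lagrangian functional.

\subsection{The branch of solutions}

We look for a solution of $-\Delta\phi+\mu\phi=g_A(\phi)$ of the form
\[
 \phi_\mu=\mu^{N/4}U_\mu(\sqrt\mu\,\cdot),\qquad U_\mu=\omega(1+y_\mu),
\]
where $y_\mu$ lies in the space $Y$ of bounded continuous real radial functions. The equation becomes
\begin{gather}
 y=\mathcal TF(A,\mu,y),\qquad \mathcal Th\coloneqq\omega^{-1}L_0^{-1}(\omega^qh),\label{fix}\\
 F(A,\mu,y)\coloneqq\omega^{2/N}\big((1+y)^p-1-py\big)+\mu^{-1/2}(1+y)^qA\big(\log(\mu^{N/4}\omega(1+y))\big).\notag
\end{gather}

\begin{Lemma}\label{lem:branch}
There is $r_0\in(0,\frac12)$ such that, for $A$ near $0$ in $X$ and $\mu\in J$, equation \eqref{fix} has a unique solution with $\|y_\mu\|_\infty\le r_0$. The functions $y_\mu$,
\[
 b_A(\mu)\coloneqq I_A(\mu,\phi_\mu)\qquad\text{and}\qquad\tau_A(\mu)\coloneqq\log\phi_\mu(0)
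\]
are smooth in $\mu$ and smooth tame in $A$. Moreover, $\tau_A'>0$ and $\phi_\mu(0)=\max\phi_\mu$. If $B\in X$ vanishes on $(-\infty,\tau_A(1)]$, then
\begin{equation}\label{abel}
 (Db_A\,B)(\mu)=-\int_1^\mu(\mu-\nu)^{N/2}k_A(\mu,\nu)B(\tau_A(\nu))\,d\nu\qquad\text{for }\mu\in[1,6],
\end{equation}
where $k_A$ is smooth and positive on $\{1\le\nu\le\mu\le6\}$, and smooth tame in $A$.
\end{Lemma}

\begin{proof}
\step1{Existence and tame estimates.}
By (a), $L_0(\omega-\omega^q)=(q^2-1+o(1))\omega^q$ as $|x|\to\infty$. We use a multiple of $\omega-\omega^q$ as a barrier outside a large ball, and (c) with elliptic estimates inside. It follows that $\mathcal T$ is bounded on $Y$.

The map $F$ is smooth in $(\mu,y)$ for $\|y\|_\infty<\frac12$, and $F=0$, $F_y=0$ when $A=0$, $y=0$. Hence $\|\mathcal TF_y\|\le\frac12$ for small $r_0$ and $A$, and the contraction principle gives $y_\mu$, smooth in $\mu$. We have
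\[
 \partial_\mu y=(1-\mathcal TF_y)^{-1}\mathcal TF_\mu .
\]
We apply Moser's product and composition inequalities in the variable $\mu$, uniformly in $x$. For $\|A\|_{C^2}\le1$ they give
\[
 \|y\|_{C^{j+1}(J,Y)}\le C_j\big(1+\|A\|_{C^{j+1}}+\|y\|_{C^j(J,Y)}\big),
\]
so $A\mapsto y$ is tame by induction. Its derivative is $B\mapsto(1-\mathcal TF_y)^{-1}\mathcal TF_AB$. Differentiating this formula repeatedly, we see that the map is smooth tame.

The same holds for $\tau_A(\mu)=\log\big(\mu^{N/4}\omega(0)(1+y_\mu(0))\big)$, and $\tau_A'>0$ for small $A$. It also holds for $b_A$, because $U_\mu=\omega+L_0^{-1}(\omega^qF)$ and, by the Pohozaev identity \cite{BeLi},
\begin{equation}\label{poho}
 b_A(\mu)+\mu m_1=\frac1N\|\nabla\phi_\mu\|_2^2=\frac\mu N\|\nabla U_\mu\|_2^2 .
\end{equation}

\step2{The level sets.}
Put $t_0\coloneqq\frac N4\log8$ and fix $\varrho_0$ with $\omega(\sqrt{\varrho_0})<\frac13e^{-t_0}\omega(0)$. Then $U_\mu(x)<e^{-t_0}U_\mu(0)$ for $|x|^2\ge\varrho_0$. Write $U_\mu(x)=\Phi(\mu,|x|^2)$. The radial equation reads
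\[
 \partial_\varrho\Phi(\mu,\varrho)=\frac14\int_0^1s^{N/2-1}\big[\Phi-\Phi^p-\mu^{-1/2}A(\log(\mu^{N/4}\Phi))\Phi^q\big](\mu,s\varrho)\,ds .
\]
This formula gains one derivative in $\varrho$, and the pure $\mu$-derivatives of $\Phi$ are controlled by Step 1. By induction, $A\mapsto\Phi\in C^\infty(J\times[0,\varrho_0])$ is smooth tame. By (a), $\partial_\varrho\Phi<0$ on this rectangle for $A=0$, and hence for small $A$. In particular, $\phi_\mu$ is maximal at $0$.

Thus $\varrho\mapsto\log\Phi(\mu,0)-\log\Phi(\mu,\varrho)$ has an inverse on $[0,t_0]$ of the form $t\mapsto t\,h_A(\mu,t)$, with $h_A$ positive, smooth, and smooth tame in $A$. For $1\le\nu\le\mu\le6$, the number $t=\tau_A(\mu)-\tau_A(\nu)$ lies in $[0,t_0]$ and equals $\mu-\nu$ times a positive smooth function. Moreover,
\[
 \big|\{\log\phi_\mu>\tau_A(\nu)\}\big|=|B_1|\big(\mu^{-1}t\,h_A(\mu,t)\big)^{N/2}.
\]
Since $\phi_\mu$ is a critical point of $I_A(\mu,\cdot)$,
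\[
 (Db_A\,B)(\mu)=-\int_{\R^N}\int_0^{\phi_\mu}B(\log s)s^q\,ds\,dx=-\int_\R B(t)e^{(q+1)t}\big|\{\log\phi_\mu>t\}\big|\,dt .
\]
The substitution $t=\tau_A(\nu)$ gives \eqref{abel}.
\end{proof}

Interior estimates on unit balls show that all $(\mu,x)$-derivatives of $U_\mu/\omega$ are bounded and depend continuously on $A$. Hence $\phi_\mu$ is a Schwartz function, smooth in $\mu$ and continuous in $A$. On $\phi$, $b$, and the function $\rho$ defined below, a prime will denote $\partial_\mu$. We have
\begin{equation}\label{bprime}
 b_A'(\mu)=M(\phi_\mu)-m_1,\qquad b_A''(\mu)=\ip{\phi_\mu'}{\phi_\mu},\qquad b_0\equiv0 .
\end{equation}

\subsection{Prescribing the function $b$}

\begin{Proposition}\label{prop:NM}
There is a continuous map $(A,\beta)\mapsto\tilde A$ from a neighborhood of $(0,0)$ in $X\times\calF$ to $X$, sending $(0,0)$ to $0$, such that
\[
 \tilde A=A\ \text{ on }(-\infty,\tau_A(1)],\qquad b_{\tilde A}=b_A\ \text{ on }[\tfrac12,1],\qquad b_{\tilde A}=b_A+\beta\ \text{ on }[1,6].
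\]
\end{Proposition}

\begin{proof}
For small $(A,B)\in X\times C_0^\infty[0,t_0]$, put $\tilde A\coloneqq A+B(\cdot-\tau_A(1))$, where $B$ is extended by zero. If $\mu\le1$, the solution $\phi_\mu$ associated with $A$ satisfies $\log\phi_\mu\le\tau_A(1)$, so it is also the solution associated with $\tilde A$. Therefore $\tau_{\tilde A}(1)=\tau_A(1)$ and $b_{\tilde A}=b_A$ on $[\frac12,1]$. It follows that
\[
 \mathcal P(A,B)\coloneqq\big(A,(b_{\tilde A}-b_A)|_{[1,6]}\big)
\]
is a smooth tame map into $X\times\calF$. By Section \ref{sec:pre}.III, it suffices to find a smooth tame right inverse of $D\mathcal P$. As $D\mathcal P$ is triangular, we only need one for the derivative of the second component with respect to $B$.

In view of \eqref{abel}, we first solve, for $\beta\in\calF$,
\[
 \int_1^\mu(\mu-\nu)^{N/2}k_{\tilde A}(\mu,\nu)\psi(\nu)\,d\nu=-\beta(\mu).
\]
If $N$ is odd, we apply to both sides the operator $\beta\mapsto\int_1^\mu(\mu-\nu)^{-1/2}\beta(\nu)\,d\nu$. This operator is injective, and on $\calF$ it commutes with differentiation. The kernel becomes
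\[
 (\mu-\nu)^{(N+1)/2}\int_0^1(1-s)^{-1/2}s^{N/2}k_{\tilde A}(\nu+s(\mu-\nu),\nu)\,ds .
\]
So, for every $N$, we may assume that the kernel is $(\mu-\nu)^n$ times a positive smooth function, with $n\in\mathbb N$. Both sides vanish at $\mu=1$ together with their first $n$ derivatives. Differentiating $n+1$ times, we obtain an equivalent equation
\[
 \psi(\mu)+\int_1^\mu k^*(\mu,\nu)\psi(\nu)\,d\nu=\beta^*(\mu),
\]
where the smooth kernel $k^*$ and $\beta^*\in\calF$ are smooth tame in $(\tilde A,\beta)$.

This Volterra equation has a unique solution, and $|\psi(\mu)|\le C\max_{[1,\mu]}|\beta^*|$ by Gronwall's inequality. Differentiation and interpolation give
\[
 \|\psi\|_{C^{j+1}}\le C_j\big(\|\beta^*\|_{C^{j+1}}+\|\psi\|_{C^j}+\|k^*\|_{C^{j+1}}\|\psi\|_{C^0}\big).
\]
Hence $\psi\in\calF$, and $\psi$ is a tame, thus smooth tame, function of $(\tilde A,\beta)$.

Finally, let $\mathcal E:\calF\to C_0^\infty[1,7]$ be a tame linear extension operator \cite[II.1.3]{Ham}. For small $\tilde A$ we have $\tau_{\tilde A}(7)<\tau_{\tilde A}(1)+t_0<\tau_{\tilde A}(9)$. Therefore $t\mapsto(\mathcal E\psi)\big(\tau_{\tilde A}^{-1}(t+\tau_{\tilde A}(1))\big)$ belongs to $C_0^\infty[0,t_0]$, and it provides the required right inverse.
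\end{proof}

\subsection{Coercivity near the branch}

Write $\phi=\phi_\mu$ and $b=b_A$, and define
\[
 Lw\coloneqq(-\Delta+\mu)w-g_A'(\phi)w=L_+\operatorname{Re}w+iL_-\operatorname{Im}w .
\]
Then $L_+\phi'=-\phi$ and $L_-\phi=0$. Since $\phi>0$, the operator $L_-$ is non-negative with kernel $\R\phi$. Let $\rho=\rho_\mu$ be the real solution of
\[
 L_-\rho=\phi'-b''\|\phi\|_2^{-2}\phi,\qquad\ip\rho\phi=0 .
\]
It is smooth in $\mu$ and continuous in $A$, with values in every $H^j$. For small $A$,
\[
 \kappa(\mu)\coloneqq\ip\rho{\phi'}=\ip{L_-\rho}\rho\ge c>0 .
\]

\begin{Lemma}\label{lem:coer}
There are $r_1,c,C>0$ such that the following hold for all $A$ near $0$.
\begin{enumerate}
\item If $\mu\in J$, $w\in E$ and $\ip w\rho=\ip w{i\phi}=0$, then $\ip{Lw}w\ge c\|w\|_E^2-C\ip w\phi^2$.
\item Every $v$ in the $r_1$-neighborhood $\mathcal V\subset E$ of $\{e^{i\theta}\omega_\mu\mid\theta\in\R,\ 1\le\mu\le5\}$ can be written as
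\begin{equation}\label{mod}
 v=e^{i\theta}(\phi_\mu+w),\qquad\ip w{\rho_\mu}=\ip w{i\phi_\mu}=0,
\end{equation}
where $\theta=\theta(v)\in\R/2\pi\mathbb Z$ and $\mu=\mu(v)\in[\frac34,\frac{11}2]$ are smooth and Lipschitz in $v$, and $w=0$ on the branch. Moreover,
\[
 I_A(\mu,v)\ge b(\mu)+c\|w\|_E^2-Cb'(\mu)^2-C(M(v)-m_1)^2 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $A=0$. By (c), $L_+\ge0$ on $\{\phi\}^\perp$. A null vector $z$ of this form satisfies $L_+z\in\R\phi$, so $z\in\R\phi'$. Since $\ip{\phi'}\rho\ne0$, and $L$ is a relatively compact perturbation of $-\Delta+\mu$, the form of $L$ is coercive on $\{\phi,\rho,i\phi\}^\perp$. Hence
\[
 \ip{Lw}w\ge c\|w\|_E^2-C\big(\ip w\phi^2+\ip w\rho^2+\ip w{i\phi}^2\big)\quad\text{for all }w\in E .
\]
This inequality persists for small $A$.

(ii) At a point of the branch, the Jacobian of $(\ip w{i\phi},\ip w\rho)$ with respect to $(\theta,\mu)$ is the diagonal matrix with entries $-\|\phi\|_2^2$ and $-\kappa$. So \eqref{mod} follows from the implicit function theorem, which also applies in $H^{-1}$. The functions $g_A'$ are equicontinuous on bounded sets and bounded by $C(1+|z|^{p-1})$. Thus
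\[
 I_A(\mu,v)=b(\mu)+\tfrac12\ip{Lw}w+o(\|w\|_E^2)
\]
uniformly in $A$. We conclude by (i) and the identity
\begin{equation}\label{massid}
 \ip w\phi=M(v)-m_1-b'(\mu)-M(w).\qedhere
\end{equation}
\end{proof}

\subsection{Choice of the nonlinearity}

We fix four smooth cutoff functions with values in $[0,1]$:
\begin{itemize}
\item $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$;
\item $\chi_0=1$ on $[\frac52,\frac92]$ and $\operatorname{supp}\chi_0\subset(2,5)$;
\item $\chi_1=0$ near $1$ and $\chi_1=1$ on $[2,6]$;
\item $\chi_2$ is defined on $[0,\infty)$, has bounded support, and $\{\chi_2=1\}=[0,\omega_5(0)]$.
\end{itemize}
For small $\sigma>0$ and for $\ell\in(0,1]$, put $K\coloneqq[3,3+\ell]$ and
\begin{gather*}
 A_\sigma(t)\coloneqq-e^{2t/N}\chi(t-\log\sigma),\qquad\delta\coloneqq\sigma+2\max_J|b_{A_\sigma}|,\\
 \beta(\mu)\coloneqq-\chi_1(\mu)b_{A_\sigma}(\mu)+\delta\chi_0(\mu)\big(e^{-1/\dist(\mu,K)}-1\big).
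\end{gather*}
As $\sigma\to0$, we have $(A_\sigma,\beta)\to(0,0)$ in $X\times\calF$, uniformly in $\ell$. Let $A$ be the image of $(A_\sigma,\beta)$ under the map of Proposition \ref{prop:NM}, and set
\[
 G\coloneqq\chi_2G_A,\qquad b\coloneqq b_A .
\]
Then $A\to0$ as $\sigma\to0$, uniformly in $\ell$. For small $\sigma$ the following properties hold.
\begin{itemize}
\item $G=0$ on $[0,\sigma]$, so (g0) is satisfied.
\item $G\le G_A$ everywhere, since $G_A>0$ on $[\omega_5(0),\infty)$. Also $G\le G_0$ on $[0,\phi_1(0)]$, since $A_\sigma\le0$.
\item $G=G_A$ on a neighborhood of the range of $\phi_\mu$ for $\mu\le\frac92$.
\item $b\ge-\delta$ on $[\frac12,6]$, with equality exactly on $K$, and
\begin{equation}\label{well}
 b(\mu)=-\delta+\delta e^{-1/\dist(\mu,K)}\quad\text{on }[\tfrac52,\tfrac92].
\end{equation}
\end{itemize}
We measure the defect of minimality by
\[
 D(v)\coloneqq|M(v)-m_1|+|\calI(v)-d| .
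\]

\begin{Proposition}\label{prop:min}
Let $\sigma$ be small. Then, for every $\ell\in(0,1]$, we have $d=-\delta$ and $\calM_d=\{e^{i\theta}\phi_\mu\mid\theta\in\R,\ \mu\in K\}$. If $D(v)$ is small, then $v\in\mathcal V$ and, with the notation of \eqref{mod},
\begin{equation}\label{defect}
 \|w\|_E^2+b(\mu)-d\le CD(v).
\end{equation}
\end{Proposition}

\begin{proof}
\step1{Compactness.}
For $\mu\in K$, \eqref{bprime} gives $M(\phi_\mu)=m_1$ and $\calI(\phi_\mu)=-\delta$. Hence $d\le-\delta<0$. Let $D(v_n)\to0$. Along a subsequence, $v_n\rightharpoonup v$ with $\calI(v)\le d$ and $0<M(v)\le m_1$. If $M(v)=t^{-N}m_1$ with $t>1$, then $v(\cdot/t)$ has mass $m_1$ and energy at most $t^N\calI(v)<d$, which is impossible. So $v\in\calM_d$, and $v_n\to v$ in $E$.

\step2{$\calM_d\subset\mathcal V$ for small $\sigma$.}
Let $\sigma_n\to0$, let $\ell_n$ be arbitrary, and let $u_n$ be corresponding minimizers. The nonlinearities satisfy $|g(z)|\le C|z|$ uniformly in $n$. Hence $(u_n)$ is bounded in $E$, the Lagrange multipliers are bounded, and $(u_n)$ is bounded in $C^1$ by elliptic regularity. Using the radial lemma, we may assume that $u_n\to u$ weakly in $E$, uniformly, and in $L^{p+1}$.

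The energy of $u_n$ is negative, while $\calI_0(u_n)\ge0$ by (b). Therefore $\|u_n\|_\infty>\phi_1(0)$, and in the limit $\|u\|_\infty\ge\omega(0)$. Since $|G-\chi_2G_0|(s)\le C\|A\|_\infty s^2$, (b) also gives
\[
 \limsup_{n\to\infty}\frac12\|\nabla u_n\|_2^2\le\int(\chi_2G_0)(u)\,dx\le\int G_0(u)\,dx\le\frac12\|\nabla u\|_2^2 .
\]
All these inequalities are thus equalities. It follows that $u=e^{i\theta}\omega_\mu$, that $u_n\to u$ in $E$, and that $\chi_2(|u|)\equiv1$. The bounds $\omega(0)\le\|u\|_\infty\le\omega_5(0)$ mean that $1\le\mu\le5$, so $u_n\in\mathcal V$ for large $n$.

\step3{Conclusion.}
The function $b+\delta$ is non-negative on $[\frac12,6]$. By Taylor's formula,
\[
 (b')^2\le C\|b+\delta\|_{C^2}(b+\delta)\quad\text{on }[\tfrac34,\tfrac{11}2],
\]
and $\|b+\delta\|_{C^2}\to0$ as $\sigma\to0$. Since $I\ge I_A$, Lemma \ref{lem:coer} (ii) yields
\[
 \calI(v)+\delta+C|M(v)-m_1|\ge\tfrac12\big(b(\mu)+\delta\big)+c\|w\|_E^2\quad\text{for }v\in\mathcal V .
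\]
Applied to a minimizer, this gives $d=-\delta$, $w=0$ and $\mu\in K$. The last assertion follows from the same inequality and Step 1.
\end{proof}

Theorem \ref{thm:main} (i) is now proved, for every $\ell$. We need one more property of $g$. Write
\[
 g'(\phi_\mu)w=V_1w+V_2\bar w,\qquad V_1=\tfrac12\big(g'(\phi_\mu)+g(\phi_\mu)/\phi_\mu\big),
\]
where in the last expression $g$ is viewed as a function on $(0,\infty)$. For $\mu\le\frac92$,
\[
 \int_0^\infty V_1\,dr=\frac{\sqrt\mu}2\int_0^\infty(p+1)U_\mu^{p-1}+\mu^{-1/2}\big((q+1)A+A'\big)\big(\log(\mu^{N/4}U_\mu)\big)U_\mu^{q-1}\,dr .
\]
As $A\to0$, this converges in $C^1$ to a positive multiple of $\sqrt\mu$. Hence, for small $\sigma$,
\begin{equation}\label{force}
 \frac d{d\mu}\int_0^\infty V_1\,dr\ge c>0\quad\text{on }[\tfrac52,\tfrac92].
\end{equation}

We now fix $\sigma$. The length $\ell$ will be fixed in Proposition \ref{prop:kick}. As $\ell$ varies, $\beta$ stays in a compact subset of $\calF$, so $A$ stays in a compact subset of $X$. The constants $c$, $C$, and those implicit in $O(\cdot)$, depend on $G$ only through $\sigma$, $\delta$, the constants obtained above, and bounds for the derivatives of $A$. They are therefore independent of $\ell$. Thresholds of smallness for $D(v)$, $\nu$ and $\eps$ may depend on $\ell$.

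\section{Motion near the set of minimizers}\label{sec:slow}

Let $K'\coloneqq\{\mu\mid\dist(\mu,K)\le r_2\}$, where $r_2>0$ is small. By \eqref{well}, $b''$ is non-negative and as small as we like on $K'$, and there
\begin{equation}\label{flat}
 |b'|+|b''|\le C(b-d)^{1/2},\qquad b-d=\dist(\mu,K)^2\,|b'| .
\end{equation}
By \eqref{defect}, $\dist(\mu(v),K)\to0$ as $D(v)\to0$. We set
\[
 \calN(w)\coloneqq g(\phi+w)-g(\phi)-g'(\phi)w,\qquad\text{so that }|\calN(w)|\le C|w|^2 .
\]

\subsection{The linearized flow}

\begin{Lemma}\label{lem:growth}
For $\mu\in K'$, the group generated by $-iL$ satisfies $\|e^{-itL}\|_{E\to E}\le C\jp t^3$.
\end{Lemma}

\begin{proof}
Let $iY_t=LY$ and $\|Y(0)\|_E=1$. The quantities $\ip{LY}Y$ and $\alpha\coloneqq\ip Y\phi$ are conserved. Write $Y=a_1\phi'+a_2i\phi+w$ with $\ip w\rho=\ip w{i\phi}=0$. Then
\[
 \ip w\phi=\alpha-a_1b'',\qquad\ip{LY}Y=\ip{Lw}w-2a_1\alpha+a_1^2b'' .
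\]
By Lemma \ref{lem:coer} (i),
\[
 c\|w\|_E^2+a_1^2b''(1-2Cb'')\le\ip{LY}Y+2a_1\alpha+2C\alpha^2 .
\]
Since $b''\ge0$ is small, we get $\|w\|_E^2\le C(1+|a_1|)$. Now $\kappa\dot a_1=\ip Y{iL_-\rho}=\ip w{i\phi'}$, whence $|a_1|\le C\jp t^2$. Finally, $\|\phi\|_2^2\,\dot a_2=-\ip{a_1\phi'+w}{L_+\phi}$, whence $|a_2|\le C\jp t^3$.
\end{proof}

\subsection{Crossing the well}

For $v$ as in \eqref{mod}, we define the momentum conjugate to $\mu$ by
\[
 P(v)\coloneqq\ip w{i\phi_\mu'} .
\]

\begin{Lemma}\label{lem:drift}
For each $C_0\ge1$ there is $\eta>0$ such that the following holds if $\ell\le\eta$ and $\nu>0$ is small. Let $v$ be an approximate solution on $[0,\frac1{2\nu}]$ with
\[
 \|e[v]\|_E\le\nu^3,\qquad D(v(0))\le C_0\nu^2,\qquad|P(v(0))|\ge\nu/C_0 .
\]
Then $\mu(v(t))$ takes values both below $3$ and above $3+\ell$.
\end{Lemma}

\begin{proof}
In this proof constants may depend on $C_0$. By \eqref{cons}, \eqref{defect} and \eqref{flat}, on the whole interval
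\[
 D(v)=O(\nu^2),\qquad\|w\|_E+|b'(\mu)|+|b''(\mu)|=O(\nu),\qquad\dist(\mu,K)=o(1).
\]

\step1{The Newton equation.}
Inserting \eqref{mod} into the definition of $e[v]$, we find
\[
 w_t+\dot\mu\phi'=-i\big[Lw+(\dot\theta-\mu)(\phi+w)-\calN(w)+e^{-i\theta}e[v]\big].
\]
We pair this with $\rho$, $i\phi$ and $i\phi'$, and use the orthogonality conditions in \eqref{mod}:
\begin{align*}
 \dot\mu\big(\kappa-\ip w{\rho'}\big)&=P+O(\nu|\dot\theta-\mu|+\nu^2),\\
 -\dot\mu P&=-\ip w{L_+\phi}-(\dot\theta-\mu)\big(\|\phi\|_2^2+O(\nu)\big)+O(\nu^2),\\
 \dot P-\dot\mu\ip w{i\phi''}&=\ip w\phi-(\dot\theta-\mu)\big(b''+O(\nu)\big)+O(\nu^2).
\end{align*}
The first two equations give $|\dot\mu|+|\dot\theta-\mu|=O(\nu)$. Together with \eqref{massid}, this yields
\begin{equation}\label{newton}
 \kappa(\mu)\dot\mu=P+O(\nu^2),\qquad\dot P=-b'(\mu)+O(\nu^2).
\end{equation}
Hence $H\coloneqq P^2/(2\kappa(\mu))+b(\mu)-d$ satisfies $\dot H=O(\nu^3)$. So there is $c_1>0$ such that, for every sufficiently small $\gamma\in(0,\frac16)$, we have $H\ge c_1\nu^2$ on $[0,3\gamma/\nu]$.

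\step2{The frequency reaches both walls.}
Suppose that $\mu(t)\ge3$ for all $t$. The case $\mu(t)\le3+\ell$ is symmetric. Then $b'(\mu)\ge0$, and \eqref{newton} gives
\[
 \dot P\le C\nu^2,\qquad\int_0^{3\gamma/\nu}b'(\mu)\,dt=O(\nu).
\]
By the second relation in \eqref{flat}, the integral of $b(\mu)-d$ over the same interval is $o(\nu)$. Thus there is $t_1\in[\gamma/\nu,2\gamma/\nu]$ at which $b(\mu)-d=o(\nu^2)$. At this time $|P(t_1)|\ge2c_2\nu$, with $c_2>0$ independent of $\gamma$.

Fix $\gamma$ so small that also $2C\gamma\le c_2$. If $P(t_1)>0$, the bound $\dot P\le C\nu^2$ gives $P\ge c_2\nu$ on $[0,t_1]$. If $P(t_1)<0$, it gives $P\le-c_2\nu$ on $[t_1,3\gamma/\nu]$. In both cases $|\dot\mu|\ge c_3\nu$ on an interval of length at least $\gamma/\nu$. So $\mu$ varies by at least $2\eta\coloneqq c_3\gamma$. If $\ell\le\eta$, this contradicts $\dist(\mu,K)=o(1)$.
\end{proof}

\section{The effect of one wave packet}\label{sec:kick}

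Fix $R=R_\Lambda$ as in \eqref{loc}, with $\Lambda$ exceeding all the norms $\|\phi_\mu\|_E$ by at least $2$. For $\mu\in K'$ we write
\[
 S(t)\coloneqq e^{it(\Delta-\mu)},\qquad V\coloneqq g'(\phi),\qquad Q(w)\coloneqq\tfrac12g''(\phi)[w,w].
\]
The coefficients of $V$ and $Q$ are smooth and supported in $B_R$. Fix $a\in C_c^\infty((0,1))$ with $a\neq0$. Let $j(s)\coloneqq\sqrt s\,J_{N/2-1}(s)$, where $J_{N/2-1}$ is the Bessel function, and define
\[
 f(x)\coloneqq|x|^{-(N-1)/2}\int a(\xi-k)\,j(\xi|x|)\,d\xi .
\]
Then $f\in\calW$, and $\hat f$ is supported in $\{k\le|\xi|\le k+1\}$. We shall use the set
\[
 \mathcal H\coloneqq\{e^{i\theta}f,\ e^{i\theta}\Delta f\mid\theta\in\R\}.
\]

\subsection{Linear scattering and the quadratic impulse}

\begin{Lemma}\label{lem:linear}
One can fix $k$, independently of $\ell$, so that for $\mu\in K'$ and $h\in\mathcal H$ there are a solution $Z=Z[h]$ of $iZ_t=LZ$ and a function $h^+\in\calW$ with the following properties. All bounds are uniform in $\mu$ and $h$.
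\begin{enumerate}
\item $\|Z(t)\|_{C^1(B_R)}=O(\jp t^{-\infty})$. In $E$ we have $Z(t)=S(t)h+O(\jp t^{-\infty})$ for $t\le0$ and $Z(t)=S(t)h^++O(\jp t^{-\infty})$ for $t\ge0$. The Fourier transform of $h^+$ is supported in $\{k\le|\xi|\le k+1\}$ and is bounded in $C^\infty$.
\item $(e^{i\theta}f)^+=e^{i\theta}f^+$ and $(e^{i\theta}\Delta f)^+=e^{i\theta}\Delta f^+$. Moreover, $\|f^+\|_2=\|f\|_2$ and $\|\nabla f^+\|_2=\|\nabla f\|_2$.
\item $\int_\R\ip{Q(Z[h_1])}{Z[h_2]}\,dt=0$ for all $h_1,h_2\in\mathcal H$.
\item For $h=e^{i\theta}f$, we have $\Gamma(Z)\coloneqq\int_\R\ip{Q(Z)}{\phi'+it\phi}\,dt\ge c>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\step1{Construction.}
We solve
\begin{equation}\label{duh}
 Z(t)=W(t)+i\int_{-\infty}^tS(t-s)VZ(s)\,ds,\qquad W(t)\coloneqq S(t)h,
\end{equation}
first on $\R\times B_R$. Put $\tilde F(\lambda)\coloneqq\int e^{i\lambda t}F(t)\,dt$. Under this transform, the operator $F\mapsto i\int_{-\infty}^tS(t-s)F(s)\,ds$, localized to $B_R$, becomes multiplication by
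\[
 \mathcal R(\lambda)\coloneqq\mathbf 1_{B_R}(-\Delta+\mu-\lambda-i0)^{-1}\mathbf 1_{B_R}.
\]
The function $\tilde W$ is smooth and supported in $\Sigma\coloneqq[k^2+\mu,(k+1)^2+\mu]$. For $h=f$,
\begin{equation}\label{Wtilde}
 \tilde W(\lambda,x)=\frac\pi\xi\,a(\xi-k)|x|^{-(N-1)/2}j(\xi|x|),\qquad\xi=\sqrt{\lambda-\mu}.
\end{equation}
We look for $\tilde Z$ supported in $\Sigma\cup(-\Sigma)$. For $\lambda\in\Sigma$, set $\psi_1(\lambda)\coloneqq\tilde Z(\lambda)$ and $\psi_2(\lambda)\coloneqq\overline{\tilde Z(-\lambda)}$. Since $\mathcal R(-\lambda)$ is a real operator, \eqref{duh} becomes the complex linear system
\begin{equation}\label{LS}
 \psi_1=\tilde W+\mathcal R(\lambda)(V_1\psi_1+V_2\psi_2),\qquad\psi_2=\mathcal R(-\lambda)(V_1\psi_2+V_2\psi_1).
\end{equation}
By Section \ref{sec:pre}.IV, $\mathcal R(\pm\lambda)$ and their derivatives are $O(1/k)$ on $\Sigma$. For large $k$, a Neumann series solves \eqref{LS}. The solution is smooth in $\lambda$ and vanishes where $\tilde W$ does, so $Z$ is a Schwartz function of $t$ with values in $L^2(B_R)$. With $\|F\|_*\coloneqq\|\jp tF\|_{L^2(\R\times B_R)}$, Plancherel's theorem gives
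\begin{equation}\label{born}
 \|Z-W\|_*\le Ck^{-1}\|W\|_*,\qquad\text{with }C\text{ independent of }k .
\end{equation}

We now define $Z$ on all of $\R\times\R^N$ by \eqref{duh}. All its time derivatives are bounded in $L^2$. By the equation, $Z$ is then bounded in every Sobolev space. By interpolation, it decays rapidly in every Sobolev norm on $B_R$. Hence (i) holds with
\[
 h^+\coloneqq h+i\int_\R S(-s)VZ(s)\,ds .
\]
Indeed, the Fourier transform of the last integral at $\xi\in\R^N$ equals that of $(V_1\psi_1+V_2\psi_2)(|\xi|^2+\mu)$ at $\xi$. This is smooth and supported in the annulus.

\step2{Proof of {\rm(ii)} and {\rm(iii)}.}
Replacing $f$ by $e^{i\theta}f$ or $e^{i\theta}\Delta f$ multiplies $\tilde W$, $\psi_1$ and $\psi_2$ by $e^{i\theta}$ or $e^{i\theta}(\mu-\lambda)$, respectively. This gives the first two identities in (ii). For $\Theta\in\{1,-\Delta\}$, the quantity $\ip{Z[f]}{iZ[-i\Theta f]}$ is constant in time. Letting $t\to\pm\infty$, we get $\ip{f^+}{\Theta f^+}=\ip f{\Theta f}$.

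For large $k$ we have $\max\Sigma<2\min\Sigma$. Then no sum of three elements of $\Sigma\cup(-\Sigma)$ vanishes, which proves (iii).

\step3{Proof of {\rm(iv)}.}
In this step constants are independent of $k$. Recall that $j$ is bounded, that $|sj'(s)|\le C(1+s)$, and that $j(s)=\sqrt{2/\pi}\cos(s-s_N)+O(1/s)$ as $s\to\infty$, for some $s_N\in\R$. From \eqref{Wtilde} we get $\|W\|_*^2\le C/k$. The quadratic form $\Gamma$ is bounded for $\|\cdot\|_*$, so \eqref{born} gives
\[
 \Gamma(Z)=\Gamma(W)+O(k^{-2}).
\]
In complex notation,
\[
 Q(W)=\tfrac12g_{zz}(\phi)W^2+g_{z\bar z}(\phi)|W|^2+\tfrac12g_{\bar z\bar z}(\phi)\bar W^2,
\]
and the coefficients are real. The time frequencies of $W^2$ and $\bar W^2$ stay away from $0$, so these terms do not contribute to $\Gamma(W)$. The function $g_z$ depends only on $|z|$, and $V_1=g_z(\phi)$. Therefore $g_{z\bar z}(\phi)\phi'=\frac12\partial_\mu V_1$. By \eqref{Wtilde} and Plancherel's theorem,
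\[
 \Gamma(W)=\frac12\iint\partial_\mu V_1|W|^2\,dx\,dt=\frac\pi2|S^{N-1}|\int\frac{|a(\xi-k)|^2}\xi\int_0^R\partial_\mu V_1(r)\,j(\xi r)^2\,dr\,d\xi .
\]
By the Riemann--Lebesgue lemma, uniformly in $\mu$, $\theta$ and $\ell$,
\[
 k\,\Gamma(W)\to\frac12|S^{N-1}|\,\|a\|_2^2\,\frac d{d\mu}\int_0^\infty V_1\,dr\quad\text{as }k\to\infty .
\]
In view of \eqref{force}, it suffices to fix $k$ large.
\end{proof}

\subsection{The nonlinear collision}

\begin{Proposition}\label{prop:kick}
One can fix $\ell\in(0,1]$ so that the following holds for all small $\eps>0$. Put $T\coloneqq\eps^{-1/(8N)}$, and let $v$ be an approximate solution on $[-T,\eps^{-2}]$ with
\[
 \|e[v]\|_E\le\eps^8,\qquad D\big(v(-T)-\eps e^{-iT\Delta}f\big)\le\eps^{16}.
\]
Then $D(v(t))=O(\eps)$ on this interval, and
\[
 \min_t\mu(v(t))\le3+C\eps,\qquad\max_t\mu(v(t))\ge3+\ell-C\eps .
\]
\end{Proposition}

\begin{proof}
The bound on $D(v(t))$ follows from \eqref{cons} and a continuity argument. By \eqref{defect} and \eqref{flat}, there are fixed numbers $\mu\in K'$ and $\theta_0$ such that, with $\phi=\phi_\mu$,
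\[
 v(-T)-\eps e^{-iT\Delta}f=e^{i(\theta_0-\mu T)}\phi+O(\eps^8)\ \text{ in }E,\qquad|b'(\mu)|+|b''(\mu)|=O(\eps^8).
\]
Put $h\coloneqq e^{-i\theta_0}f$ and $Z\coloneqq Z[h]$. On $[-T,T]$ we write
\[
 v(t)=e^{i(\theta_0+\mu t)}(\phi+\zeta(t)),\qquad\zeta=\eps Z+z .
\]
Then
\begin{equation}\label{zeq}
 iz_t=Lz-\calN(\zeta)+e_0,\qquad\|e_0\|_E\le\eps^8,\qquad\|z(-T)\|_E\le C\eps^8 .
\end{equation}

\step1{$\|z(t)\|_E\le C\eps^2\jp t^3$ for $|t|\le T$.}
We argue by continuity, assuming $\|z\|_E\le\eps^{2-1/N}$ up to time $t$. We apply Duhamel's formula for $e^{-itL}$ and split the source. First,
\[
 \calN(\zeta)-\calN(z)=\eps\int_0^1\big(g'(\phi+z+s\eps Z)-g'(\phi)\big)Z\,ds .
\]
This function is supported in $B_R$ by \eqref{loc}. Its norm in $E$ is at most
\[
 C\eps(\eps+\|z\|_E)\|Z\|_{C^1(B_R)}=\eps^2O(\jp t^{-\infty}).
\]
By Lemma \ref{lem:growth}, it contributes at most $C\eps^2\jp t^3$ to $\|z(t)\|_E$.

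Next, $|\calN(z)|+|\nabla\calN(z)|\le C\min\{1,|z|\}(|z|+|\nabla z|)$. Consider the admissible Strichartz pair $(\alpha,r)=(4+\frac4N,2+\frac2N)$. We have $\|iz_t+\Delta z\|_E\le C\eps^{2-1/N}$. On any time interval of length at most $1$, the Strichartz estimates \cite{Caz} thus give $\|z\|_{L^\alpha W^{1,r}}\le C\eps^{2-1/N}$. Using $\min\{1,|z|\}\le|z|^{2/N}$ and H\"older's inequality, we obtain on such an interval
\[
 \|\calN(z)\|_{L^{\alpha'}W^{1,r'}}\le C\|z\|_{L^\infty E}^{2/N}\|z\|_{L^\alpha W^{1,r}}\le C\eps^{(2-1/N)(1+2/N)}\le C\eps^{2+2/N}.
\]
Since $V$ is bounded on $E$, the inhomogeneous Strichartz estimate into $L^\infty E$ also holds for $e^{-itL}$ on these intervals. We sum over $O(T)$ intervals and use Lemma \ref{lem:growth}. The contribution of $\calN(z)$ is then at most $CT^4\eps^{2+2/N}\le C\eps^2$. The contributions of $e_0$ and $z(-T)$ are smaller. As $\eps^2T^3=o(\eps^{2-1/N})$, the continuity argument closes.

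It follows that $\calN(\zeta)$ is supported in $B_R$ and that
\begin{equation}\label{quad}
 \|\calN(\zeta)-\eps^2Q(Z)\|_{L^1}\le C\eps^3\jp t^6 .
\end{equation}
Also, by \eqref{zeq}, every solution $Y$ of $iY_t=LY$ satisfies
\begin{equation}\label{sympl}
 \frac d{dt}\ip z{iY}=\ip{\calN(\zeta)-e_0}Y .
\end{equation}

\step2{$D(\phi+z(T))=O(\eps^4)$.}
Let $\Theta\in\{1,-\Delta\}$ and take $Y=Z[-i\Theta h]$ in \eqref{sympl}. We integrate over $[-T,T]$ and use \eqref{quad} with Lemma \ref{lem:linear} (i)--(iii). The term of order $\eps^2$ vanishes up to $O(\eps^\infty)$, and we find
\begin{equation}\label{cross}
 \ip{z(T)}{\Theta S(T)h^+}=O(\eps^3).
\end{equation}
Put $h^-\coloneqq h$. Up to a phase and an error $O(\eps^\infty)$ in $E$,
\[
 v(\pm T)=\phi+z(\pm T)+\eps S(\pm T)h^\pm .
\]
We have $\ip\phi{\Theta S(\pm T)h^\pm}=O(\eps^\infty)$. By \eqref{loc}, the free wave changes $\int G$ only by $O(\eps^\infty)$. Using \eqref{cross}, the bound on $z(-T)$, and Lemma \ref{lem:linear} (ii), we therefore get
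\begin{align*}
 M(v(\pm T))&=M(\phi+z(\pm T))+\tfrac12\eps^2\|f\|_2^2+O(\eps^4),\\
 \calI(v(\pm T))&=\calI(\phi+z(\pm T))+\tfrac12\eps^2\|\nabla f\|_2^2+O(\eps^4).
\end{align*}
By \eqref{cons}, the values of the left-hand sides at $T$ and $-T$ differ by $O(\eps^8T)$. Since $D(\phi+z(-T))=O(\eps^8)$, the claim follows.

\step3{$P(\phi+z(T))\ge c\eps^2$.}
The function $Y=\phi'+it\phi$ solves $iY_t=LY$. From \eqref{sympl} and \eqref{quad} we get
\[
 \ip{z(T)}{i\phi'}-T\ip{z(T)}\phi=\eps^2\Gamma(Z)+O(\eps^3T^8).
\]
By Steps 1 and 2, and since $M(\phi)=m_1+O(\eps^8)$, we have $\ip{z(T)}\phi=O(\eps^4T^6)$. As $T\le\eps^{-1/16}$, it follows that
\[
 \ip{z(T)}{i\phi'}=\eps^2\Gamma(Z)+o(\eps^2).
\]
Let $\phi+z(T)=e^{i\theta_1}(\phi_{\mu_1}+w)$ be the decomposition \eqref{mod}. Then $|\theta_1|+|\mu_1-\mu|\le C\|z(T)\|_E$, and
\[
 w=z(T)-i\theta_1\phi-(\mu_1-\mu)\phi'+O(\|z(T)\|_E^2).
\]
Hence
\[
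 P(\phi+z(T))=\ip{z(T)}{i\phi'}-\theta_1b''(\mu)+O(\eps^4T^6)=\eps^2\Gamma(Z)+o(\eps^2),
\]
and we conclude by Lemma \ref{lem:linear} (iv).

\step4{Conclusion.}
For $t\ge T$, set $v_1(t)\coloneqq v(t)-\eps e^{it\Delta}f^+$. Up to a phase, $v_1(T)=\phi+z(T)+O(\eps^\infty)$. By \eqref{subtract}, $\|e[v_1]\|_E\le\eps^8+O(\eps^\infty)$. By Steps 2 and 3, $v_1(T+\cdot)$ satisfies the hypotheses of Lemma \ref{lem:drift} with $\nu=\eps^2$ and a constant $C_0$ independent of $\ell$. We fix $\ell\le\eta(C_0)$. Then $\mu(v_1(t))$ takes values below $3$ and above $3+\ell$ on $[T,T+\frac12\eps^{-2}]\subset[T,\eps^{-2}]$. Since $\mu(v)=\mu(v_1)+O(\eps)$, the proof is complete.
\end{proof}

\section{Secular drift: proof of Theorem \ref{thm:main} (ii), (iii) and Corollary \ref{cor:main}}\label{sec:end}

The function $G$ is now fixed, and $\mu_-=3$, $\mu_+=3+\ell$. Equation \eqref{nls} and the set $\calM_d$ are invariant under $u(t)\mapsto\bar u(-t)$. We may therefore prove the theorem for $t\to-\infty$, with radiation $u_-=\bar u_+$. By Proposition \ref{prop:min}, the analogue of \eqref{decomp} is equivalent to
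\begin{equation}\label{past}
 \dist_E\big(u(t)-e^{it\Delta}u_-,\calM_d\big)\to0\quad\text{as }t\to-\infty .
\end{equation}
In that case $\mu(t)=\mu\big(u(t)-e^{it\Delta}u_-\big)+o(1)$. Note that $D$ is Lipschitz on bounded subsets of $E$.

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Let $u_n$ solve \eqref{nls} with $u_n(-n)=\phi_3+e^{-in\Delta}u_-$. By the conservation laws, $(u_n)$ is bounded in $L^\infty(\R,E)$. Given $\gamma\in(0,1)$, choose $h\in\calW$ with $\|h-u_-\|_E\le\gamma$. By \eqref{cons} and \eqref{subtract}, there is $t_\gamma<0$, independent of $n$, such that
\[
 D\big(u_n(t)-e^{it\Delta}h\big)\le C\gamma\quad\text{for }-n\le t\le t_\gamma .
\]
Here $C$ depends on $\|u_-\|_E$ but not on $\gamma$. By Proposition \ref{prop:min}, for these $n$ and $t$,
\begin{equation}\label{unif}
 \dist_E\big(u_n(t)-e^{it\Delta}u_-,\calM_d\big)\le o_\gamma(1),
\end{equation}
where $o_\gamma(1)\to0$ as $\gamma\to0$.

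The functions $\partial_tu_n$ are bounded in $H^{-1}$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $u_n(t)\rightharpoonup u(t)$ in $E$ for every $t$. Then $g(u_n(t))\to g(u(t))$ in $L^2$, so $u$ satisfies Duhamel's formula. By uniqueness in $L^2$, $u$ is the solution in $C(\R,E)$ with datum $u(0)$. The distance to the compact set $\calM_d$ is weakly lower semicontinuous. Hence \eqref{unif} passes to the limit and gives \eqref{past}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
For $h\in\calW$ and $\eps>0$, put
\[
 t_\eps\coloneqq-2\eps^{-2},\qquad h_\eps\coloneqq h+\eps e^{-it_\eps\Delta}f .
\]

\step1{One crossing.}
We claim that there is $\eps(h)>0$ with the following property. If $\eps<\eps(h)$ and $\|u_--h_\eps\|_E<\eps^{17}$, then for every solution satisfying \eqref{past}, the function $\mu(u(t)-e^{it\Delta}u_-)$ comes within $C\eps$ of both $\mu_-$ and $\mu_+$ at times $t\le-\eps^{-2}$. Here $C$ does not depend on $h$.

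By \eqref{past} and the conservation laws, $\sup_t\|u(t)\|_E$ is bounded in terms of $\|h\|_E$. Set $v_1\coloneqq u-e^{it\Delta}h_\eps$, and let $O_h$ and $C_h$ indicate dependence on $h$. By \eqref{past} and \eqref{subtract},
\[
 \limsup_{t\to-\infty}D(v_1(t))\le C_h\eps^{17},\qquad\|e[v_1](t)\|_E=O_h\big(\jp t^{-\infty}+\jp{t-t_\eps}^{-\infty}\big).
\]
Integrating \eqref{cons} from $-\infty$, we get $D(v_1(t_\eps-T))\le\eps^{16}$ for small $\eps$. Now put
\[
 v(t)\coloneqq u(t+t_\eps)-e^{i(t+t_\eps)\Delta}h\quad\text{for }t\in[-T,\eps^{-2}].
\]
On this interval $t+t_\eps\le-\eps^{-2}$, so $\|e[v]\|_E=O_h(\eps^\infty)$ by \eqref{subtract}. Moreover, $v(-T)-\eps e^{-iT\Delta}f=v_1(t_\eps-T)$. Proposition \ref{prop:kick} applies to $v$. Since $\|u_--h\|_E\le C\eps$, the claim follows.

\step2{The set $\calG$.}
Let $\mathcal O_n$ be the union of the open balls of center $h_\eps$ and radius $\eps^{17}$, over all $h\in\calW$ and $0<\eps<\min\{\eps(h),1/n\}$. Since $h_\eps\to h$ as $\eps\to0$, the open set $\mathcal O_n$ is dense in $E$. By Step 1, for $u_-\in\bigcap_n\mathcal O_n$ both $\mu_-$ and $\mu_+$ are limit points of $\mu(t)$ as $t\to-\infty$. We let $\calG$ be the complex conjugate of this intersection.

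Finally, put $h^0\coloneqq0$ and $h^n\coloneqq(h^{n-1})_{\eps_n}$. We choose $\eps_n<\min\{\eps(h^{n-1}),2^{-n}\}$, decreasing so fast that $\|f\|_E\sum_{l>n}\eps_l<\eps_n^{17}$. Then
\[
 u_-\coloneqq\sum_{n\ge1}\eps_ne^{2i\eps_n^{-2}\Delta}f
\]
belongs to every $\mathcal O_n$. It has compact Fourier support, and it is small if $\eps_1$ is small. For $0\le s\le1$ we have $\||x|^se^{it\Delta}f\|_2\le C\jp t^s$. Hence $\||x|^su_-\|_2\le C\sum_n\eps_n^{1-2s}$, which is finite for $s<\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $\mu\in K$, \eqref{poho} and $\calI(\phi_\mu)=b(\mu)=d$ give
\[
 \int G(\phi_\mu)\,dx=\frac N2(d+\mu m_1)-d,
\]
which is strictly increasing in $\mu$. Fix $r\in(2,2+\frac4N)$. Free $H^1$ waves tend to $0$ in $L^r$, and $|g(z)|\le C|z|^{r-1}$. Hence
\[
 \int G(u(t))\,dx=\int G(\phi_{\mu(t)})\,dx+o(1),
\]
and this has no limit by Theorem \ref{thm:main} (iii). For the same reason, a decomposition as in (ii) would give $\int G(u(t))\,dx\to\sum_j\int G(Q_j)\,dx$, which is impossible.

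If $w$ were as in (i), conservation of mass and energy together with \eqref{decomp} would give $M(w)=m_1$ and $\calI(w)=d$. Then $w(0)$ would be a constrained minimizer in $H^1$, and so $w$ would be a standing wave. Thus $\int G(w(t))\,dx$ would be constant and $\int G(u(t))\,dx$ would converge, a contradiction.
\end{proof}

\begin{Remark}\label{rem:conv}
Let $u_-\in\calW$, let $u$ satisfy \eqref{past}, and put $v\coloneqq u-e^{it\Delta}u_-$. By \eqref{cons}, \eqref{subtract} and \eqref{defect}, both $\|e[v]\|_E$ and the remainder $\|w\|_E$ in \eqref{mod} are $O(\jp t^{-\infty})$ as $t\to-\infty$. The first two modulation equations in the proof of Lemma \ref{lem:drift} give $|\dot\mu|\le C(\|w\|_E+\|e[v]\|_E)$. Hence the frequency converges.
\end{Remark}

\begin{thebibliography}{99}\small

\bibitem{Agm} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

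\bibitem{BeLi} H. Berestycki, P.-L. Lions, Nonlinear scalar field equations I, Arch. Rational Mech. Anal. 82 (1983), 313--345.

\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CaLi} T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982), 549--561.

\bibitem{CHS5} X. Chen, J. Holmer, S. Shen, Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation, arXiv:2611.17243.

\bibitem{CHS3} X. Chen, J. Holmer, S. Shen, A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation, arXiv:2611.17291.

\bibitem{CHSc} X. Chen, J. Holmer, S. Shen, Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences, arXiv:2612.11685.

\bibitem{CGIT24} S. Cingolani, M. Gallo, N. Ikoma, K. Tanaka, Normalized solutions for nonlinear Schr\"odinger equations with $L^2$-critical nonlinearity, arXiv:2410.23733.

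\bibitem{CGIT25} S. Cingolani, M. Gallo, N. Ikoma, K. Tanaka, Normalized ground states for NLS equations with mass critical nonlinearities, arXiv:2507.00639.

\bibitem{CoPe} A. Comech, D. Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, Comm. Pure Appl. Math. 56 (2003), 1565--1607.

\bibitem{CuMa} S. Cuccagna, M. Maeda, Long time oscillation of solutions of nonlinear Schr\"odinger equations near minimal mass ground state, arXiv:1809.06584.

\bibitem{DST} S. Dovetta, E. Serra, P. Tilli, Action versus energy ground states in nonlinear Schr\"odinger equations, Math. Ann. 385 (2023), 1545--1576.

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, Comm. Math. Phys. 300 (2010), 205--242.

\bibitem{Ham} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982), 65--222.

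\bibitem{HiTa} J. Hirata, K. Tanaka, Nonlinear scalar field equations with $L^2$ constraint: mountain pass and symmetric mountain pass approaches, Adv. Nonlinear Stud. 19 (2019), 263--290.

\bibitem{JeLu} L. Jeanjean, S.-S. Lu, On global minimizers for a mass constrained problem, arXiv:2108.04142.

\bibitem{Kap} A. E. Kaplan, Bistable solitons, Phys. Rev. Lett. 55 (1985), 1291--1294.

\bibitem{Kwo} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LiSo} B. Liu, A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv:2501.07732.

\bibitem{MRS} J. Marzuola, S. Raynor, G. Simpson, A system of ODEs for a perturbation of a minimal mass soliton, arXiv:0905.0513.

\bibitem{Str} W. A. Strauss, Existence of solitary waves in higher dimensions, Comm. Math. Phys. 55 (1977), 149--162.

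\bibitem{Tao04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, Dyn. Partial Differ. Equ. 1 (2004), 1--48.

\bibitem{Tao07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007), 1--53; arXiv:math/0611402.

\bibitem{Vai} B. R. Vainberg, Asymptotic Methods in Equations of Mathematical Physics, Gordon and Breach, 1989.

\bibitem{We83} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem{We85} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.

\end{thebibliography}

\end{document}
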